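# Refael–Moore entanglement in a disordered chain of interacting Majorana fermions: a proof at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations disagree on whether the infinite-randomness fixed point (IRFP) of the random Majorana chain survives four-fermion interactions. We prove that its entanglement law does. For independent bounded hoppings with any nonzero amount of disorder, and a fixed small coupling of either sign, the ground-state von Neumann entropy grows logarithmically with effective central charge $(\ln 2)/2$. The convergence holds in probability. The proof combines a convergent renormalization group (RG), uniform in the hopping sequence, with local unitaries that remove the singlets one at a time.

***Introduction—*** Disordered critical points have arbitrarily small energy denominators, which makes their stability against interactions hard to decide. A basic test case is the open interacting Majorana chain

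$$
\mathcal H=-\sum_j\left(\mathrm i t_j\gamma_j\gamma_{j+1}+g\,\gamma_j\gamma_{j+1}\gamma_{j+2}\gamma_{j+3}\right),\tag{1}
$$

with $2N$ Majorana operators, or equivalently $N$ spins. When the $t_j$ are identically distributed, the ensemble is self-dual.

***Infinite-randomness hallmarks—*** At $g=0$ the strong-disorder RG leads to Fisher's IRFP [1]. Majoranas pair over all distances, with energies $e^{-\Gamma}$ at lengths $\Gamma^2$. Refael and Moore [2] counted the pairs crossing a cut and obtained, for the first $n$ spins,

$$
S(n)\simeq\frac{c_{\rm eff}}6\ln n,\qquad c_{\rm eff}=\frac{\ln 2}2 .\tag{2}
$$

***IRFP and interactions—*** Fisher expected interactions to be irrelevant [1], but decimation generates couplings of ever higher order [3]. Milsted *et al.* [4] saw the entropy saturate for repulsive coupling. Karcher, Sonner and Mirlin [5] argued that even weak repulsion localizes the chain, and reported $c_{\rm eff}=1/2$ for attraction. Chepiga and Laflorencie [6] instead found Eq. (2) by DMRG for $-1\le g\le 2$. Recent anomaly arguments [7,8] support long-range entanglement, but do not fix its coefficient.

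***Main results—*** We turn the numerical entropy law of Ref. [6] into a theorem at weak coupling.

**Theorem.** *Let the $t_j$ be independent, with a common nondegenerate law supported in a compact subset of $(0,\infty)$. There is $g_0>0$, depending only on this law, such that the following holds for each fixed $|g|\le g_0$. The ground state of (1) is unique. For fixed $0<a<1$ and $n=\lfloor aN\rfloor$, its von Neumann entropy satisfies*

$$
\frac{S(n)}{\ln n}\longrightarrow\frac{\ln 2}{12}\quad\text{in probability as }N\to\infty .
$$

*In particular, $\liminf \overline{S(n)}/\ln n\ge(\ln2)/12$.*

This covers the box distributions of Refs. [5,6]. The threshold $g_0$ is small, and we do not reach couplings of order one.

We choose units in which the one-particle hoppings lie in $[t_-,1]$. A *chain* $Y$ is any finite interval of sites with Hamiltonian (1). One bond may be *weakened*, meaning that all terms crossing it are multiplied by $s\in(0,1]$. We normalize $\operatorname{tr}1=2^{|Y|/2}$, also for odd $|Y|$, and write $\rho_\beta$ for the Gibbs state. Constants $c$, $C$ and those implied by $\lesssim$ do not depend on the chain.

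The proof uses three deterministic statements, valid for small $|g|$ and proved in the Supplemental material.

**Proposition 1 (landscape).** *Every chain has renormalized hoppings $\tau_j>0$, defined by a translation-covariant rule, with $|\ln(\tau_j/t_j)|\le C|g|$. If two chains have the same couplings on an interval $I$, then*

$$
\sum_{j\in I}|\ln(\tau_j/\tilde\tau_j)|\le C|g|\ln(2+|I|).
$$

Define the landscape by $U_{j+1}-U_j=(-1)^j\ln\tau_j$. Let $A$ be the antisymmetric matrix with $A_{j,j+1}=\tau_j$, and put $G_\mu=(\mu+A)^{-1}$.

**Proposition 2 (purity).** *Suppose all nonzero eigenvalues of $\mathrm iA$ exceed $\varepsilon\le1$ in modulus. Then, whenever the error term is small,*

$$
\operatorname{tr}\rho_\beta^2=2^{-(|Y|\bmod 2)/2}\left[1+O\big(|Y|(\beta\varepsilon)^{-1/5}\big)\right].
$$

Taking $\beta\to\infty$ shows that an even chain has a unique ground state.

For a bond $(x,x+1)$, let $z_L$ and $z_R$ be the diagonal entries of $G_\mu$ at $x$ and $x+1$ after the bond is removed. Call the bond *$(M,\beta)$-quiet* if two conditions hold.

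- **(Q1)** $z_Lz_R$, $\mu z_L$ and $\mu z_R$ are all $\lesssim(\mu+e^{-M})^2$ for $c/\beta\le\mu\le1$.
- **(Q2)** The bond is the middle junction of four consecutive intervals of total length $O(M)$. Across each, $U$ changes by at least $M$. On them, $G_\mu(y,y)\lesssim\mu$ for $e^{-M}\le\mu\le1$.

**Proposition 3 (quiet bonds).** *There is $C_1$ with the following property. Let $\Gamma$ be large, $M=C_1\ln\Gamma$ and $\ln\beta\le2\Gamma$. Let $v$ be the sum of the terms crossing an $(M,\beta)$-quiet bond, which may be the weakened one. Then the connected imaginary-time correlation obeys*

$$
\langle v(\sigma);v\rangle_\beta\le\Gamma^{-30}\sigma^{-2}\qquad(\Gamma^{1/2}\le\sigma\le\beta/2).
$$

***Entanglement entropy—*** We now prove the theorem. The *origin* $o=2n$ is the position of the entanglement cut.

*A Brownian landscape.* Let $\Xi(I)$ be the total increment of $U$ in the isolated chain $I$. These variables are independent for intervals with disjoint bonds. By Proposition 1, $\Xi(I)$ approximates the increment over $I$ in any larger chain, and is additive, with errors $C|g|\ln(2+|I|)$. A shift by one site reverses its sign in law, so its mean is $O(\ln(2+|I|))$.

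Halving $I$ repeatedly writes $\Xi(I)$ as $\sum(-1)^j\ln t_j$ plus additivity errors. At length $2^l$ these errors are independent and bounded by $C|g|(l+1)$. By Hoeffding's inequality their centered total is sub-Gaussian with scale $C|g||I|^{1/2}$. For small $g$, therefore, $\Xi(I)$ is sub-Gaussian with variance of order $|I|$.

Divide each side of the origin into blocks of lengths $i^2$, $i=1,2,\dots$, and apply Skorokhod embedding to the centered block variables. After $i$ blocks the distance is of order $i^3$. The additivity errors and oscillations inside blocks are $i^{1+o(1)}$, and the embedding clock fluctuates by $i^{5/2+o(1)}$. We obtain a two-sided Brownian motion $B$ and a deterministic increasing clock $\mathsf t(y)\asymp y$ with

$$
|U_{o+y}-U_o-B(\mathsf t(y))|\le|y|^{0.43}+C_*,\tag{3}
$$

where $C_*$ is a random variable independent of $N$.

*Slopes.* Restrict $B$ to the chain, and add walls $+\infty$ on the left and $-\infty$ on the right. A $\Gamma$-minimum is a point from which the path rises by $\Gamma$ on both sides before going lower. $\Gamma$-maxima are defined likewise. These extrema divide the path into alternating slopes [9,10].

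Increase $\Gamma$ from $\Gamma_0=(\ln N)^{1/8}$. The slope containing the origin runs through a sequence $\mathfrak s_0\subset\mathfrak s_1\subset\cdots$ that ends with the whole chain. Let $h_i$ be the height of $\mathfrak s_i$ and $r_i$ its largest counter-movement. The slope $\mathfrak s_{i+1}$ appears at $\Gamma=r_{i+1}$ in one of two ways:

- In a *flip*, $h_i=\Gamma$. The slope joins both neighbors and the direction reverses.
- In a *merge*, a neighbor of height $\Gamma$ is absorbed together with the next slope. The direction is unchanged.

Put $\Delta=\Gamma^{0.95}$. With probability tending to one, every such event satisfies:

(a) $\mathfrak s_{i+1}$ has at most $\Gamma^{2.1}$ sites.

(b) $h_i\ge r_i+5\Delta$. In a merge, $h_i\ge\Gamma+5\Delta$. In a flip, the counter-movements of both neighbors are at most $\Gamma-5\Delta$.

(c) If $\mathfrak s_i=[u,v]$ descends, its bottom lies $5\Delta$ below the minimum between $u$ and the origin. Its top lies $5\Delta$ above the maximum between the origin and $v$. The reflected statement holds if it ascends.

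To see this, consider the events with $\Gamma\in[2b,4b)$ for dyadic $b$. On each half-line, successive $b$-slopes are independent. Their heights are $b$ plus an exponential variable of mean $b$, except for the first, whose height is exponential. Their durations have exponential tails on the scale $b^2$ [9].

Except with probability $o(1/b)$, the first $\ln^2b$ slopes on each side include both directions with height above $4b$, and last less than $b^2\ln^3b$. They then contain all these $\mathfrak s_{i+1}$. Each margin in (b) and (c) is either at least $b$, or a nonzero integer combination of at most four of their extremal values. Such a combination has density $O(1/b)$. The failure probability is thus $O(b^{-0.04})$, which is summable over dyadic $b$.

The walls affect scales $\Gamma\le\epsilon\sqrt N$ with probability $O(e^{-c/\epsilon^2})$. Above $\epsilon\sqrt N$, Brownian scaling leaves a tight number of events, whose margins are almost surely positive on the scale $\sqrt N$. Letting $\epsilon\to0$ proves (a)–(c).

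By (3) and Proposition 1, the same margins hold up to $o(\Delta)$ for the landscapes of all subchains used below. We regard a descending slope as a chain from an odd site to an even site, and an ascending slope as a chain from an even site to an odd site. Let $S_i$ be the ground-state entropy of the chain $\mathfrak s_i$ across the origin.

*Finding quiet bonds.* Fix an event and take $\mathfrak s_i=[u,v]$ descending. The other case follows by a shift of one site. Set

$$
\ln\beta=\Gamma+\Delta\ \text{ for a merge},\qquad \ln\beta=\Gamma-\Delta\ \text{ for a flip}.
$$

Call a block of $d$ bonds, $d$ even, *good* if $\sum(-1)^j\ln t_j$ lies in $[-2\sqrt d,-\sqrt d]$. Its probability is bounded below for large $d$. If $|g|\le c/\sqrt d$, every landscape drops by at least $\sqrt d/2$ across it.

A *good stretch* consists of $2\lceil8M/\sqrt d\rceil$ consecutive good blocks, so each half drops by at least $4M$. Fix $d$ so large that a good stretch has probability at least $\Gamma^{-0.1}$.

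Look for a good stretch just after the first passages of $y\mapsto\Xi([u,y])$ through decreasing levels spaced by $\Gamma^{0.2}$. These are stopping times, and the trials use disjoint bonds. A window of levels of width $\Delta$ is therefore crossed without a success with probability at most $e^{-\Gamma^{0.6}}$. A union bound covers all starting sites, windows and dyadic scales.

Choose such a stretch between $\Delta$ and $2\Delta$ above $U_v$. Let $(x,x+1)$ be its middle bond, with $x$ even. By (c), $x\ge o+c\Delta$. We use the following bounds, derived in the Supplemental material:

$$
\begin{aligned}
z_L&\le\mu\sum_{y<j<x}e^{2(U_x-U_j)}+\mu^{-1}e^{2(U_x-U_y)}&&(y\le x\text{ even}),\\
z_R&\le\mu\sum_{x<j<y}e^{2(U_j-U_{x+1})}+\mu^{-1}e^{2(U_y-U_{x+1})}&&(y>x\text{ odd}).
\end{aligned}\tag{4}
$$

They involve only increments on one side of the bond. Weakening the bond or shortening the chain changes those increments by less than $M/4$, by Proposition 1.

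Put $H=U_u-U_x$, with $H=\infty$ at a wall. The first-passage property gives $U_j\ge U_x+3M$ between $u$ and the stretch. Take $y=u$ in the first bound and $y$ at the end of the stretch in the second:

$$
z_L\lesssim\mu+e^{-2H}/\mu,\qquad z_R\lesssim\mu+e^{-8M}/\mu .
$$

This proves (Q1), except for the product when $\mu<e^{-H-3M}$. In that range take $y=v$ in the second bound. By (b), $U_j\le U_u-\Delta$ on $[x,v]$, so

$$
z_Lz_R\lesssim\Gamma^3e^{-\Delta}+e^{-2h_i+o(\Delta)}\mu^{-2}\le e^{-2M}.
$$

Applying (4) inside the stretch gives (Q2). The bond is therefore quiet for every $s$.

The mirror construction gives a quiet bond to the left of the origin. No bond is needed on a side where $\mathfrak s_i$ ends at a wall. We call the interval between the two bonds the *core*.

*Cutting.* Weaken a quiet bond from $s=1$ to $s=\beta^{-2}$. In an energy eigenbasis with Gibbs weights $\pi_a$,

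$$
\left(\frac{d\rho_\beta}{d\ln s}\right)_{ab}=(v-\langle v\rangle)_{ab}\,\frac{\pi_a-\pi_b}{E_a-E_b}.
$$

Split this expression smoothly at $|E_a-E_b|\approx\Gamma^{-1/2}$. The high-frequency part is $\mathrm i[K,\rho_\beta]$, with $K$ the quasi-adiabatic generator [11]. It averages the real-time evolution of $v$ against a filter that decays faster than any power beyond times $\Gamma^{1/2}$. By the Lieb–Robinson bound, $K$ can be truncated within distance $c\Delta$ of the bond, with an error smaller than any power of $\Gamma$. The truncated generator is even and does not cross the origin.

For the low-frequency part $X$, the Cauchy–Schwarz inequality gives

$$
\|X\|_1^2\le\sum_{a,b}\frac{2|X_{ab}|^2}{\pi_a+\pi_b}\lesssim\int_{\Gamma^{1/2}}^{\beta/2}\sigma\,\langle v(\sigma);v\rangle_\beta\,d\sigma\lesssim\Gamma^{-29}.
$$

The middle step uses $|\pi_a-\pi_b|/|E_a-E_b|\le(\pi_a+\pi_b)\min(\beta,|E_a-E_b|^{-1})$ and the spectral representation of the correlation.

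Integrate over $\ln s$ and then drop the remaining coupling, at a cost $O(1/\beta)$. Repeat for the second bond. For either of the chains $\mathfrak s_i$ and $\mathfrak s_{i+1}$ we obtain

$$
\big\|\rho_\beta-\mathcal U(\rho_{\rm left}\otimes\rho_{\rm core}\otimes\rho_{\rm right})\mathcal U^\dagger\big\|_1\lesssim\Gamma^{-13},\tag{5}
$$

where $\mathcal U$ is a product of even unitaries on the two sides of the origin.

*Counting.* For an even chain starting at an odd site, the nonzero entries of $A^{-1}$ are $\pm e^{U_y-U_x}$ with $x<y$. Its one-particle gap is thus at least $|Y|^{-1}e^{-r}$, where $r$ is its largest rise. For the opposite parity, rises are replaced by drops.

By (b) and Proposition 2, the core is pure up to negligible errors. So are the outer pieces of $\mathfrak s_i$, and those of $\mathfrak s_{i+1}$ in a merge.

In a flip, the two outer pieces of $\mathfrak s_{i+1}$ are odd. Deleting the site at $u$, or at $v$, splits each into even chains with counter-movements below $\Gamma-4\Delta$. By interlacing, each piece has one zero mode and no other low mode. Proposition 2 then makes $\rho_{\rm left}\otimes\rho_{\rm right}$ an equal mixture of two states of opposite parity. Each of the two has entropy $\frac12\ln2$ between the pieces.

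The ground state has definite parity and the largest Gibbs weight. By (5), it is within trace distance $O(\Gamma^{-6})$ of $\mathcal U$ applied to the core ground state times one of these outer states. The Fannes inequality and (a) give

$$
S_{i+1}=S_i+\tfrac12\ln2\cdot\mathbf 1_{\rm flip}+O(\Gamma^{-3}).
$$

The errors sum to $o(1)$, and $S_0\le\Gamma_0^{2.1}=o(\ln N)$.

For two-sided Brownian motion, the number of flips at scales in $[1,\Gamma]$, divided by $\ln\Gamma$, tends almost surely to $1/3$. This was derived in Ref. [10] and proved in Ref. [12]. Our chain has the same flips from $\Gamma_0$ to $\epsilon\sqrt N$, and a tight number above that scale. The total is $(\frac16+o(1))\ln N$, which proves convergence in probability. Fatou's lemma gives the statement about the mean. ∎

***Discussions and conclusions—*** Weak interactions change the landscape by a quasi-local amount, and each Majorana pair crossing the cut still carries $\frac12\ln2$. At small $|g|$ this excludes both the saturation reported in Refs. [4,5] and a return to $c_{\rm eff}=1/2$. It also shows that the leading entropy is self-averaging.

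Three parts of the picture in Ref. [6] are not established here: couplings of order one, the gap and correlation exponents, and the matching upper bound for the disorder average. The last would need control of the entropy in the exceptional samples discarded above.

---

## Supplemental material

The *type* of a site is its parity. Throughout, $n$ now labels RG steps.

***Free chain and useful weights—*** Put $e_j=e^{(-1)^jU_j}$, so that $\tau_je_je_{j+1}=1$. Let $f^\pm$ be the positive solutions of

$$
f^+_{j+1}-f^+_{j-1}=\mu e_j^2f^+_j,\qquad f^-_{j-1}-f^-_{j+1}=\mu e_j^2f^-_j,\tag{S1}
$$

vanishing just beyond the left and right ends respectively. Normalize the constant $f^+_jf^-_{j+1}+f^+_{j+1}f^-_j$ to $\mu$. Then

$$
|G_\mu(x,y)|=e_xe_yf^+_xf^-_y/\mu\quad(x\le y),\qquad z_L=e_x^2f^+_x/f^+_{x+1}.
$$

Summing (S1) from $y$ to $x$, and using that $f^+$ increases on each type, gives the first bound in (4). The second is its mirror image.

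Define

$$
w_x^2=\mu G_\mu(x,x),\quad p_x=\tfrac12\ln\frac{f^+_x}{f^-_x},\quad W(x,y)=w_xw_ye^{|p_x-p_y|},\quad\nu(x,y)=\sum_{j\text{ between }x,y}w_j^2 .
$$

In the monomer–dimer expansion [13] of $Z_I=\det(\mu+A_I)$, $w_x^2$ is the probability of a monomer at $x$.

Let $\|K\|_\mu$ be the largest operator norm of $|K|$ or $|K^T|$ on the two $\ell^\infty$ spaces with weights $ef^\pm$. This norm is submultiplicative and dominates the $\ell^2$ norm. It is equivalent to $\sup_xw_x^{-2}\sum_y|K(x,y)|W(x,y)$, maximized over $K$ and $K^T$.

Primes refer to a lower frequency $\mu'=\mu/\lambda$. Write

$$
\varrho_x=w'_x/w_x,\qquad\kappa=W'(x,y)/W(x,y),\qquad\eta=|p'_x-p'_y| .
$$

**Lemma 1.** *For bounded $\mu$ and $\tau_j$:*

(a) $\mu\lesssim w_x\le1$ and $1/\lambda\le\varrho_x\le1$. For opposite types, $\kappa\lesssim1/\lambda$ and $\mu e_xe_y\lesssim W$. For equal types,

$$
\eta\le|p_x-p_y|,\quad\kappa\le\min(\varrho_x,\varrho_y)^2,\quad\min(1,\eta)\kappa\lesssim\lambda^{-2},\quad\varrho_y\le\varrho_xe^{|p_x-p_y|}.
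$$

(b) For $\lambda\le2$, $|p_x-p_y|\ge\eta+\nu'(x,y)\ln\lambda-C$.

(c) For equal types with $\eta\le1$, $\nu(x,y)\lesssim\lambda$.

(d) If $\ln\tau_j$ changes by $\alpha_j$ with $|\alpha_j|\le\epsilon w_j^2$, then $w$, $z_L$ and $z_R$ change by factors $1+O(\epsilon)$. The difference $p_x-p_y$ changes by $O(\epsilon)(1+\nu(x,y))$.

(e) $\|G_\Lambda\|_\mu\le3/\mu$ for $\Lambda\ge2\mu$.

*Proof.* (a) By the spectral theorem, $\mu G_\mu(x,x)$ increases with $\mu$ and $G_\mu(x,x)/\mu$ decreases. The same holds for half-chains. Hence, for $x<y$ of equal type, the ratios $f^+_y/f^+_x$ and $f^-_x/f^-_y$ are at least one and increase with $\mu$. This gives the statements about $w$, $\varrho$ and $\eta$, and the first bound on $\kappa$ for equal types.

For the others use

$$
T:=\frac{Z_{(x,y)}}{\tau_x\cdots\tau_{y-1}}=\frac{e_xe_y}{\mu}\left(f^-_xf^+_y-(-1)^{y-x}f^+_xf^-_y\right).
$$

This is a polynomial in $\mu$ with nonnegative coefficients. For opposite types, $T(0)=e_xe_y$ and $W\asymp\mu T$. For equal types, $T(0)=0$ and $\mu T=W(1-e^{-2|p_x-p_y|})$.

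(b) Removing a bond changes $\mu G_\mu$ by $O(1)$ in trace norm, so $\mu\partial_\mu\ln Z_I=\nu(I)+O(1)$. For equal types apply this to $f^\pm$, which are proportional to half-chain determinants. For opposite types apply it to $T$.

(c) Let $M_0$ and $M_1$ be the sums of $e_j^2$ over the two types between $x$ and $y$. Iterating (S1) gives $e^{2\eta}\ge1+\mu'^2M_0M_1$. For an even interval between $x$ and $y$, the monomer expansion gives

$$
Z(\mu)/Z(0)\le\sum_j(\mu^2M_0M_1)^j/j!^2\le e^{C\lambda}.
$$

Convexity of $\ln Z$ in $\ln\mu$ bounds $\mu\partial_\mu\ln Z$ by $C\lambda$.

(d) Interpolate in $\alpha$, and use $1/z_L(j)=\mu+\tau_{j-1}^2z_L(j-1)$. The derivative $u_j$ of $\ln(\tau_j^2z_L(j))$ obeys

$$
u_j=-(1-a_j)u_{j-1}+2\alpha_j,\qquad a_j=\mu z_L(j)\ge w_j^2.\tag{S2}
$$

Thus $|u_j|\lesssim\epsilon$. Telescoping gives $\sum a_j|u_{j-1}|\lesssim\epsilon+\sum|\alpha_j|$ over any interval. Pairing consecutive $u_j$ bounds $\sum(u_j-\alpha_j)$ in the same way. Up to sign, this sum is the derivative of $\ln(e_yf^+_y/e_xf^+_x)$. The argument for $f^-$ is identical.

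(e) Let $F^\pm$ solve (S1) at $\Lambda$. Summation by parts gives

$$
\begin{aligned}
(\Lambda+\mu)\sum_{y\le x}e_y^2F^+_yf^+_y&=F^+_{x+1}f^+_x+F^+_xf^+_{x+1},\\
(\Lambda-\mu)\sum_{y>x}e_y^2F^-_yf^+_y&\le F^-_xf^+_{x+1}+F^-_{x+1}f^+_x .
\end{aligned}
$$

Insert $f^+_{x+1}/f^+_x\le(\Lambda/\mu)F^+_{x+1}/F^+_x$ and the normalization of $F^\pm$. This bounds $|G_\Lambda|\,ef^+$ by $(3/\mu)\,ef^+$. The other weight is treated by reflection. ∎

***Norms and the contraction estimate—*** We use the Grassmann integral for (1). Up to a constant phase, its quadratic form at frequency $\omega$ is $D=\omega+A$. Time reversal makes every time-translation-invariant two-point kernel real, odd in $\omega$ between equal types, and even between opposite types.

For time-dependent kernels, $\|\cdot\|_\mu$ includes integration over time with weight $(1+\mu|\sigma|)^k$. For a set $X$ of space-time points put

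$$
W(X)=\prod_{X}w_x\;\exp\big[(1-2\theta)\operatorname{ran}X+\theta\operatorname{tour}X\big].
$$

Here $\operatorname{ran}X=\max p-\min p$. The quantity $\operatorname{tour}X$ is the length of the shortest closed tour through $X$ in the metric $|\Delta p|+\frac{k}{2\theta}\ln(1+\mu|\Delta\sigma|)$. Deleting points lowers the exponential factor. Joining two sets by a line costs at most $e^{|\Delta p|}(1+\mu|\Delta\sigma|)^k$.

An interaction with antisymmetric kernels $V_q$ has norm

$$
\|V\|_\mu=\sum_qa^q\sup_{x_1}\frac1{\mu w_{x_1}^2}\sum_{x_2,\dots,x_q}\int|V_q(X)|\,W(X),
$$

with the first point, the *anchor*, held fixed. For a *source* inserted at a given time, we sum over all points, omit $1/(\mu w_{x_1}^2)$, and let the tour visit that time.

We choose $\theta$ small, then $k$, then the scale ratio $L$, then the radius $a$, and finally $g$. Exponents in powers of $L$ and $\mu$ denoted $C$, $C_0$ or $c$ do not depend on $k$.

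We use the standard tree bound [14,15]. Let a Gaussian field $\zeta$ have covariance $\mathcal C$ with $\|\mathcal C\|_\mu\le\alpha/\mu$. Suppose $\mathcal C(x,y)/w_xw_y$ has determinant bound $b$. Measure an even functional $\mathcal V(\varphi,\zeta)$ with radius $a_\zeta\ge Cb$ on the $\zeta$ legs. Then the term of order $j$ in $-\ln\mathbb E_\zeta e^{-\mathcal V}$ has norm at most

$$
\|\mathcal V\|\big(C\alpha\|\mathcal V\|/a_\zeta^2\big)^{j-1}.\tag{S3}
$$

The same estimate holds with vertices replaced by sources. Our weights are admissible by the joining property, and Pfaffians are covered by $\mathrm{Pf}^2=\det$.

**Lemma 2.** *Let $\Phi$ be a kernel whose rows satisfy*

$$
\int|\Phi(y,x;\sigma)|(1+\mu'|\sigma|)^kd\sigma\lesssim w'_yw'_x\,e^{-|p'_y-p'_x|-c\nu'(y,x)}.\tag{S4}
$$

*For two points of equal type with $\eta\le1$, suppose that subtracting a multiple of one row from the other improves this bound by the factor*

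$$
\pi=\min\big(1,\ \eta+\mu'|\Delta\sigma|+1/\lambda\big).
$$

*Give $\varphi$ any fixed multiple of the radius $a$, and give $\zeta$ the radius $a\lambda^{-5}$. For large $\lambda$, and $V$ containing only degrees $q\ge4$,*

$$
\|V(\Phi\varphi+\zeta)\|_{\mu'}\le\lambda^{-1/4}\|V\|_\mu .
$$

*For sources the factor is $\lambda^{-5/4}$ in degrees $q\ge4$ and $C/\lambda$ in degree two.*

*Proof.* Fix the old legs $X$, and first take no $\zeta$ legs. Summing over the new legs with (S4) gives $C^qW'(X)$. There are two ways to improve this.

First, only the two new legs extreme in $p'$ use the full decay in (S4), and one leg is the anchor. Some remaining leg $y$ therefore gives the factor

$$
\xi(y)=\sum_zw_z'^2e^{-|p'_z-p'_y|/2-c\nu'(y,z)}.
$$

Second, antisymmetry allows row subtractions, so each of several disjoint pairs gives a factor $\pi$. We set $\pi=1$ when $\eta>1$.

For three points, twice the range is the sum of the three distances. With Lemma 1(b), this shows that estimating $W'$ at $2\mu'$ supplies a spare factor $e^{-c\nu'}$ across $X$. We may therefore anchor the old norm at any leg $y$. If $x$ is the new anchor, the remaining sums are

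$$
\sum_yw_y^2e^{-c\nu'(x,y)}\times\{\varrho_y^2,\ \xi(y),\ 1\}\ \lesssim\ \{1,\ \lambda,\ \lambda^2\}.\tag{S5}
$$

The middle bound follows by exchanging the sums and applying Lemma 1(c) to unit intervals of $p'$. The normalization $1/\mu'$ costs one more factor $\lambda$.

Using the old optimal tour for both weights gives

$$
\frac{W'(X)}{W(X)}\le\mathfrak r^{1-2\theta}\prod_{\rm edges}\kappa^\theta\left(\frac{1+\mu'|\Delta\sigma|}{1+\mu|\Delta\sigma|}\right)^{k/2},\qquad \mathfrak r=e^{\operatorname{ran}'X-\operatorname{ran}X}\prod_X\varrho_y .
$$

For up to two pairs, the time factors reduce $\pi$ to $\min(1,\eta)+1/\lambda$, at a cost $C^q$. Let $\varrho=\max_X\varrho_y$.

Suppose both types occur. Choose a triple of legs containing both types and both new extremes. The three-point identity expresses its contribution to $\mathfrak r$ as the square root of the product of its three $\kappa$'s. Two of its pairs have opposite types, so $\mathfrak r\lesssim\lambda^{-1}\kappa^{1/2}\varrho$, where $\kappa$ belongs to the equal-type pair. Lemma 1(a) gives

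$$
\mathfrak r\lesssim\lambda^{-1}\varrho^2,\qquad\pi\,\mathfrak r\lesssim\lambda^{-2}\varrho .
$$

If only one type occurs, use the first two and the last two legs as pairs. Then $\mathfrak r\le\kappa_1\kappa_2\le\varrho^4$ and $\pi_1\pi_2\mathfrak r\lesssim\lambda^{-2}\varrho^2$.

For $\varrho\le\lambda^{-2/3}$ we have $\mathfrak r\lesssim\lambda^{-7/3}$, and use the middle sum in (S5). Otherwise the subtracted bound is $\lesssim\lambda^{-4/3}\varrho^2$, and we use the first sum. In both cases the total factor is $C^q\lambda^{-1/3+C\theta}$.

For large $q$ we need a gain per leg. Each tour edge gives $\lambda^{-\theta/2}$, unless it joins equal types with $\eta\le\lambda^{-1/2}$ and $\mu|\Delta\sigma|\le\lambda^{1/2}$. Such an edge has $\pi\lesssim\lambda^{-1/2}$, and at least a third of these edges can be chosen disjoint. The last sum in (S5) then gives $C^q\lambda^{3-\theta q/3}$. Use this for $q>20/\theta$, and the previous estimate for smaller $q$.

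With $j\ge1$ legs of $\zeta$, apply the large-$q$ estimate to the edges avoiding them. The radius supplies $\lambda^{-5j}$, which suffices. For sources there is no anchor sum, and the same inequalities give the stated factors. ∎

The large-$q$ estimate uses only the tour. It shows that one step costs at most $\lambda^{C_0}$ if quadratic terms are included, if the range factor is omitted, or if two fixed points are added to $X$.

**Lemma 3.** *Let $P$ be a static antisymmetric kernel between opposite types, with $\|P\|_\mu\le\delta\mu$ and $\delta$ small. There are hoppings $\tilde\tau$ and a type-preserving matrix $E$ such that*

$$
E^T(A+P)E=\tilde A,\qquad|\ln(\tilde\tau_j/\tau_j)|\lesssim\delta w_j^2,\qquad\|E-1\|_{\mu/2}\lesssim\delta .
$$

*The last norm uses the weights of $\tilde\tau$.*

*Proof.* For $y<y'$ of opposite type, telescoping gives

$$
\psi_{y'}=\pm\frac{e_{y'}}{e_{y+1}}\psi_{y+1}+\sum_z\pm e_{y'}e_z(A\psi)_z,
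$$

where $y<z<y'$ and $z$ has the type of $y$. Hence $P=\dot A+K^TA+AK$, where $\dot A_{y,y+1}=\alpha_y\tau_y$ and

$$
|\alpha_y|\le e_y\sum_{y'>y}|P(y,y')|e_{y'},\qquad|K(z,y)|\le e_z\sum_{y'>z}|P(y,y')|e_{y'} .
$$

Lemma 1(a) gives $|\alpha_y|\lesssim\delta w_y^2$. Equation (S1) gives the four bounds

$$
\begin{aligned}
\sum_y|K|e_yf^-_y&\lesssim\delta\mu e_z\sum_{y'>z}e_{y'}^2f^-_{y'}\le\delta e_zf^-_z,\\
\sum_y|K|e_yf^+_y&\lesssim\frac{\delta\mu e_z}{f^+_{z+1}}\sum_{y<z}e_y^2(f^+_y)^2\le\delta e_zf^+_z,\\
\sum_z|K|e_zf^+_z&\le\mu^{-1}\sum_{y'}|P|e_{y'}f^+_{y'}\lesssim\delta e_yf^+_y,\\
\sum_z|K|e_zf^-_z&\le\mu^{-1}f^-_{y+1}\sum_{y'}|P|e_{y'}\lesssim\delta e_yf^-_y .
\end{aligned}
$$

Thus $\|K\|_\mu\lesssim\delta$.

For $0\le t\le1$, apply this decomposition to $E_t^TPE_t$ relative to $A_t$, and solve $\dot E_t=-E_tK_t$. Then $E_t^T(A+tP)E_t=A_t$. Measure the kernels at frequency $\mu(1-t/2)$. By Lemma 1(b,d), the decrease in frequency absorbs the change of hoppings, so the bounds persist up to $t=1$. ∎

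***The flow—*** As in Ref. [16], we absorb quadratic terms into the Gaussian measure at every step. Put $\mu_n=L^{-n}$. At step $n$ the integrand is $e^{-V_n(S_n\psi)}$, and $\psi$ has covariance $\mathcal D_n^{-1}$, where

$$
\mathcal D_n=\omega+A_n+Q_n(\omega).
$$

The operator $S_n$ is a smoothing kernel. We first work at $\beta=\infty$ and prove by induction that $V_n$ contains only degrees $q\ge4$, with

$$
\|V_n\|_{\mu_n}\le\delta_n:=C|g|L^{-n/5},
$$

and that $Q_n$ has norm $\lesssim\delta_0\mu$ on $|\omega|\lesssim\mu$ for every $\mu\le\mu_n$.

Initially $S_0=1$ and $Q_0=0$. The initial norm is $O(|g|)$ also for a weakened bond, because each quartic term crossing it carries the factor $s$.

*Splitting the covariance.* Let $\mu=\mu_{n+1}$ and $\Lambda=16\mu$. Let $\chi(\omega)$ be a smooth even cutoff, equal to one for $|\omega|\le\Lambda$ and zero for $|\omega|\ge2\Lambda$. Dropping the index $n$, define

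$$
F=\frac{\Lambda^2}{\Lambda^2+\omega^2-A^2},\quad\mathcal F=\chi F^{2k+1},\quad J=(1-\mathcal F)D^{-1},
$$

$$
R=(1+JQ)^{-1}J,\quad\Psi=(1+JQ)^{-1}\mathcal F .
$$

Since $\Psi=1-R\mathcal D$ and $\mathcal D^T=-\mathcal D$,

$$
\mathcal D^{-1}=\Psi\mathcal D^{-1}\Psi^T+(R-\Psi R^T).
$$

Accordingly, $S\psi$ is replaced by $\Phi\varphi+\zeta$, where

$$
\varphi=\chi F\psi,\qquad\Phi=S(1+JQ)^{-1}\tilde\chi F^{2k},
$$

and $\tilde\chi$ is a slightly wider cutoff. The field $\zeta$ has covariance $S(R-\Psi R^T)S^T$. The next smoothing kernel will be $\chi F$ times a matrix from Lemma 3.

The kernel $J$ is regular at $\omega=0$. It and its frequency derivatives are built from resolvents at frequencies at least $\Lambda$. Lemma 1(e) bounds all these kernels in the weights at $8\mu$. The Neumann series converge because $\delta_0\ll L^{-C}$.

The rows of $F$ have $\ell^2$ norm $\lesssim w$, since $F^2\le F$. Gram's inequality then gives the hypotheses of (S3) with $\alpha,b\lesssim L^C$. In the first step we also use the determinant bound for the full free covariance [15,17].

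We check Lemma 2 with $\mu'=4\mu$. The kernel $F$ preserves types and is a multiple of the equal-type part of a resolvent. It therefore satisfies (S4), by Lemma 1(b). Multiplication by kernels bounded at $2\mu'$ preserves that bound.

Next, $AJ=1-\mathcal F-\omega J$ is bounded. By Lemma 1(b,d), $S$ equals a filter commuting with $A$, up to $O(\delta_n)$. Up to that error, $A\Phi$ and $\partial_\sigma\Phi$ obey (S4) with an extra factor $\mu'$. Now telescope between two rows as in Lemma 3, and use

$$
\mu'\sum_ze_z^2f^\pm_z=|f^\pm_y-f^\pm_x|\lesssim\eta f^\pm_x
$$

at frequency $\mu'$. This gives the required factor $\pi$.

*Closing the induction.* Choose $a$ so large that $aL^{-5}\gg b$. Lemma 2 and (S3) bound the integrated interaction by $CL^{-1/4}\delta_n$.

Let $P_{n+1}(\omega)$ be its quadratic part, expressed in $\psi$. Apply Lemma 3 to $P_{n+1}(0)$, obtaining $A_{n+1}$ and $E_{n+1}$. Set $S_{n+1}=\chi FE_{n+1}$ and

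$$
\omega+Q_{n+1}=E_{n+1}^T\big[\omega+Q_n+P_{n+1}(\omega)-P_{n+1}(0)\big]E_{n+1}.\tag{S6}
$$

The remaining terms form $V_{n+1}$. Lemma 1(b,d) converts their norm to the new hoppings at frequency $\mu_{n+1}$, at a cost $C^q$ absorbed by the radius. The hoppings change by

$$
|\ln(\tau^{(n+1)}_j/\tau^{(n)}_j)|\lesssim\delta_{n+1}w_j^2 .\tag{S7}
$$

These changes are summable. By Lemma 1(b,d), all later hoppings have weights at $\mu_m/2$ dominated by those of step $m$ at $\mu_m$. Lemma 1(a) then gives the following **transfer rule**. When a kernel of step $m$ is measured at a later frequency $\mu$, its equal-type part costs $O(1)$ and its opposite-type part costs $O(\mu_m/\mu)$.

By time reversal, $P_m(\omega)-P_m(0)$ is $O(\delta_m\omega)$ between equal types and $O(\delta_m\omega^2/\mu_m)$ between opposite types. Its norm on $|\omega|\lesssim\mu$ is therefore $\lesssim\delta_m\mu$. Products of the $E_m$ are $1+O(\delta_0)$.

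Iterating (S6) proves the bound on $Q$ and closes the induction. It also gives $\|Q(\omega)\|_{\ell^2}\lesssim\delta_0|\omega|$. The limits of the $\tau^{(n)}_j$ define $\tau_j$, and (S7) proves the first part of Proposition 1.

*Finite temperature.* Use the same Gaussian data on the Matsubara frequencies. The vertices differ from the antiperiodized ones above through trees of duration greater than $\beta/4$, and through periodic images of the covariance. Spending half of the time moments bounds the error created at step $n$ by $C\delta_n(\mu_n\beta)^{-k/2}$.

Keep these errors, including their quadratic parts, in the interaction. Each later step multiplies them by at most $L^{C_0}$. For $k/2>C_0+1$, the accumulated error obeys the same bound. The flow ends at $\mu_n\beta\asymp1$, when the cutoff contains no Matsubara frequency.

***Locality of the landscape—*** We finish the proof of Proposition 1. Choose $n_*=O(\ln(2+|I|))$ with $\delta_{n_*}\le|g|/|I|$. By (S7), steps beyond $n_*$ contribute $O(|g|)$ to the required sum.

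Put $\ell=C'\ln(2+|I|)$ and $I_0=I$. Obtain $I_{n+1}$ by removing from each end of $I_n$ an interval with $\nu\approx\ell$, measured at $\mu_{n+1}$. We claim that, for $n\le n_*$, the two flows restricted to $I_n$ differ by at most

$$
|g|L^{Cn}e^{-c\ell}.
$$

The difference is measured in the norms above for $V$, $Q$ and $E$, and relative to $w_j^2$ for $\ln\tau_j$. There are three contributions to the induction step.

1. The recursion (S2) forgets its boundary value by the factor $\prod(1-a_j)\le e^{-\nu}$. Inside the buffer, the two sets of weights are therefore comparable. By Lemma 1(d), the free resolvents differ only by this exponentially small amount and the inherited error.
2. Every kernel in the step, including those in Lemma 3, is bounded at a higher frequency than the one at which it is needed. By Lemma 1(b), terms connecting $I_{n+1}$ to the complement of $I_n$ have a spare factor $e^{-c\ell}$.
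3. All other terms are the same convergent series, evaluated on nearly equal inputs. Their Lipschitz constant is at most $L^C$.

This proves the claim. For large $C'$, the differences inside the $I_n$ sum to $O(|g|)$.

Outside $I_n$, use (S7) for each flow separately. Lowering the frequency does not increase $w$, and the changes of hoppings multiply $w$ by a bounded factor. The removed region thus has $\nu=O((n+1)\ell)$ in both chains. Its contribution is

$$
\lesssim\sum_n\delta_n(n+1)\ell\lesssim|g|\ln(2+|I|).\qquad∎
$$

***Purity—*** We prove Proposition 2. Run the flow until it has ended for both $\beta$ and $2\beta$. The field-independent terms equal $\beta$ times a common constant, up to an error

$$
\lesssim\sum_n|Y|\,\beta\mu_n\,\delta_n(\mu_n\beta)^{-k/2}\lesssim|Y|\beta^{-1/5}.
$$

The Gaussian normalizations combine into $\prod_\omega d(\omega)^{1/2}$. Here $d=\det\mathcal D$, divided by the constant determinants of the changes of variables.

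Let $m=|Y|\bmod2$. Compare $d$ with $d_*=\omega^m(\omega^2+1)^{(|Y|-m)/2}$, whose partition function is explicit. Since $Q/\omega$ is small, taking a Schur complement on $\ker A$ shows that $\ln(d/d_*)$ is smooth. Formula (S6) gives

$$
\int\big|\partial_\omega^3\ln(d/d_*)\big|\,d\omega\lesssim|Y|\Big(\varepsilon^{-2}+\sum_n\delta_n\mu_n^{-2}\Big).
$$

Poisson summation replaces the frequency sum by an integral, with an error $\beta^{-2}$ times this bound. Consequently, at both temperatures,

$$
\ln\operatorname{tr}e^{-\beta\mathcal H}=-\beta e_0+\tfrac m2\ln2+O\big(|Y|(\beta\varepsilon)^{-1/5}\big),
$$

with the same $e_0$. The ratio $\operatorname{tr}e^{-2\beta\mathcal H}/(\operatorname{tr}e^{-\beta\mathcal H})^2$ proves Proposition 2. ∎

***Correlations at a quiet bond—*** We prove Proposition 3. Insert $v$ as a source, and let $O_n$ be the field-dependent term linear in it at step $n$. Besides the source norm $\|O_n\|$, we use two variants:

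- $\|O_n\|^\circ$ omits the range factor.
- $\|O_n\|^\bullet$ adds the sites $x,x+1$ to the range and the tour.

By the remark after Lemma 2, $\|O_n\|^\bullet\lesssim\mu_n^{-C_0}$. There are $O(\Gamma)$ steps in all.

*A bound without smallness.* The quadratic part of $O_n$ is a sum of terms $q_m$, generated at steps $m\le n$ and composed with the product $\Pi_{mn}$ of the later kernels $\Phi$. We first show that

$$
\|\Pi_{mn}\|_{\mu_n}\lesssim1+n-m.
$$

At $\omega=0$, each $\Phi$ is a product of filters $F$ and a matrix $E$. The resolvent identity gives $\|F\|_{\mu'}\le\Lambda^2/(\Lambda^2-\mu'^2)$, and changes of hoppings cost $O(\delta_j)$. The product at $\omega=0$ is therefore bounded.

Its first derivative is a sum of $n-m$ terms, each $O(1/\mu_n)$ by the transfer rule. The Taylor remainder is $O(\omega^2)$ between equal types and $O(\omega^3)$ between opposite types. It gains $L^{-2}$ at each step, which beats the bounded norm of the new factor.

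An opposite-type term in $q_m$ gains $\mu_n/\mu_m$ by Lemma 1(a). An equal-type term has zero time integral, by time reversal, and gains the same factor. Terms of higher degree contract by Lemma 2, and attaching an interaction vertex costs $\delta_n$.

By induction, $\|q_m\|\lesssim\mu_m^{7/6}$, the higher-degree part of $O_n$ is $\lesssim\mu_n^{7/6}$, and

$$
\|O_n\|\lesssim\Gamma^C\mu_n .
$$

*Smallness at low frequencies.* Put $\epsilon=\mu_n+e^{-M}$. By (Q1) and the half-chain recursion, the four sites $x-1,\dots,x+2$ have $w\lesssim\epsilon$ at scale $n$. Two of them of opposite type have $ww\lesssim\mu_n\epsilon$.

For a leg $y$ of $q_m$, let $y^*$ be the one of these sites with the same type and on the same side of the bond. Lemma 1(a) gives $\varrho_y\le\varrho_{y^*}e^{|p_y-p_{y^*}|}$, with $p$ taken at scale $m$.

The two leg weights at scale $n$, including the time factor for equal types, thus have two bounds:

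$$
w_yw_{y'}\,\mu_m^{-C}\mu_n\,\epsilon\;e^{|p_y-p_{y^*}|+|p_{y'}-p_{y'^*}|}
\qquad\text{and}\qquad
w_yw_{y'}\,\frac{\mu_n}{\mu_m}\,e^{|p_y-p_{y'}|}.
$$

Across an unweakened bond, $p$ changes by $O(\ln(1/\mu_m))$. Across the weakened bond it increases by $\ln(1/s)$, up to the same error. It is increasing on each type. Hence the three distances sum to at most $2\operatorname{ran}\{y,y',x,x+1\}+C\ln(1/\mu_m)$.

The geometric mean of the two bounds, summed using $\|q_m\|^\bullet$, is therefore $\lesssim\mu_m^{-C}\mu_n\epsilon^{1/2}$. Interpolate with the earlier bound $\mu_n\mu_m^{1/6}$, and restore the tour weight by Hölder's inequality. This gives

$$
\|O_n\|^\circ\lesssim\Gamma^C\mu_n(\mu_n+e^{-M})^c .\tag{S8}
$$

*Smallness at intermediate frequencies.* Let $e^{-M}\le\mu_n\le\Gamma^{-1/4}$. On the four intervals of (Q2), $w\asymp\mu_n$. For equal types, (S1) gives

$$
|p_y-p_z|\ge|\ln(e_y/e_z)|-|\ln(w_y/w_z)|,
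$$

so $p$ advances by at least $M-C$ across each interval.

Consider $O_n$ before the last $k$ factors $F$ are applied. A term with a leg outside the two inner intervals gains $\mu_n^{-C}e^{-cM}$ on passing from $\|\cdot\|^\bullet$ to $\|\cdot\|^\circ$.

Otherwise, follow one leg through these $k$ factors. Each step that stays in the four intervals gives $\sum w^2\lesssim M\mu_n^2\le\mu_n$. Leaving them costs $e^{-cM}$. Thus

$$
\|O_n\|^\circ\lesssim\mu_n^{-C}\big(\mu_n^k+e^{-cM}\big).\tag{S9}
$$

Use (S9) for $\mu_n\ge e^{-c'M}$, with $c'$ small, and (S8) below that frequency. For any prescribed $P$, large $k$ and $C_1$ then give

$$
\|O_n\|^\circ\le\Gamma^{-P}\mu_n\qquad(\mu_n\le\Gamma^{-1/4}).
$$

*Two sources.* The connected correlation is the field-independent term bilinear in sources at times $0$ and $\sigma$. The bilinear terms generated at step $n$ carry a factor $(1+\mu_n\sigma)^{-k/4}$ from the tour. Apart from it, their full norm is $\lesssim\Gamma^C\mu_n^2$, and their norm without range is $\lesssim(\|O_n\|^\circ)^2$.

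After $j$ further steps, the full norm has gained $L^{-j/2}$ by Lemma 2. The other norm has lost at most $L^{C_0j}$. Either one bounds the contribution to the field-independent term. Interpolating and summing over $j$ gives

$$
|\langle v(\sigma);v\rangle_\beta|\lesssim\Gamma^C\sum_n\mu_n^2\left(\frac{\|O_n\|^\circ}{\mu_n}\right)^c(1+\mu_n\sigma)^{-k/4}.
$$

For $\mu_n\le\Gamma^{-1/4}$ use the preceding bound. For larger $\mu_n$ and $\sigma\ge\Gamma^{1/2}$, we have $\mu_n\sigma\ge\Gamma^{1/4}$. Taking $P$ and $k$ large proves Proposition 3. ∎
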